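\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Ht}{\widetilde H}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Garsia--Haiman ideals]{Garsia--Haiman ideals for current algebras: distributivity, fusion products and the $n!/k$ conjecture}
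\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homogeneous ideals defining the Garsia--Haiman quotients of Weyl modules for current algebras in two variables. For the partitions occurring in a one-box Pieri rule, we show that these ideals generate a distributive lattice, and we compute the characters of its subquotients. This proves the Science Fiction conjecture and the $n!/k$ conjecture of Bergeron and Garsia. We deduce the Schur positivity of all Macdonald intersection polynomials and find the defining ideals of a family of fusion products.
\end{abstract}
\maketitle

\section{Introduction}
Let $S_n$ act diagonally on $R=\C[x_1,\dots,x_n,y_1,\dots,y_n]$. By Schur--Weyl duality, each $S_n$-stable ideal of $R$ defines a cyclic module for the current algebra $\lie{sl}_d\otimes\C[u,v]$, and a sum of ideals defines the largest common quotient of the corresponding modules. We are concerned with the ideals $J_\alpha$ that Garsia and Haiman \cite{GH93} attached to the partitions $\alpha$ of $n$. The dual of $R/J_\alpha$ is the space $M_\alpha\subset R$ spanned by all derivatives of a generalized Vandermonde determinant. Haiman \cite{Hai01} proved that
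\[
\dim M_\alpha=n!\qquad\text{and}\qquad \Frob M_\alpha=\Ht_\alpha ,
\]
where $\Frob$ is the bigraded Frobenius series and $\Ht_\alpha$ is the modified Macdonald polynomial.

This does not tell us how the spaces $M_\alpha$ meet each other. In 1999 Bergeron and Garsia \cite{BG99} predicted the answer for partitions obtained from one diagram by removing a corner. Their prediction is known as the \emph{Science Fiction conjecture}, and its numerical part as the \emph{$n!/k$ conjecture}. We prove it, along with a counterpart for adding a box. Put $T_\alpha=\prod_{(i,j)\in\alpha}q^it^j$.

\begin{thm*}
Let $\alpha^1,\dots,\alpha^k$ be distinct partitions of $n$ such that
\begin{itemize}
\item[(A)] all are contained in one partition $\mu$ of $n+1$, or
\item[(B)] all contain one partition $\gamma$ of $n-1$.
\end{itemize}
Write $M_i=M_{\alpha^i}$ and $T_i=T_{\alpha^i}$.
\begin{enumerate}
\item There are bigraded $S_n$-submodules $M^K\subset R$, for $\emptyset\ne K\subseteq\{1,\dots,k\}$, with
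\[
M_1+\dots+M_k=\bigoplus_K M^K,\qquad M_i=\bigoplus_{K\ni i}M^K .
\]
Hence the spaces $M_i$, and likewise the ideals $J_{\alpha^i}$, generate a distributive lattice.
\item For every $K$,
\[
\Frob M^K=\frac1{\prod_{j\notin K}T_j}\;\sum_{i=1}^k(-T_i)^{k-|K|}\Big(\prod_{j\ne i}\frac{T_j}{T_j-T_i}\Big)\Ht_{\alpha^i}.
\]
\item The dimension of $M_1\cap\dots\cap M_k$ is
\[
\frac{n!}{k}\ \text{ in case (A)},\qquad n!\int_0^1\binom{k-1-s}{k-1}\,ds\ \text{ in case (B)}.
\]
\end{enumerate}
\end{thm*}

\noindent
In particular, the right hand side of (2) is Schur positive. For $K=\{1,\dots,k\}$ in case (A), it is the Macdonald intersection polynomial studied by Kim, Lee and Oh \cite{KLO23}. For $k=2$ its positivity is Butler's conjecture, which was proved recently by Guo, Kang and Xiong \cite{GKX26}. As far as we know, the dimension of the actual intersection was open even for $k=2$, apart from special shapes such as hooks \cite{Arm22} and two-row diagrams \cite{KM26b}.

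Our motivation comes from the approach of Fourier \cite{Fou15} to current algebras in one variable. There, homogeneous ideals are used to connect three problems: presenting fusion products \cite{FL99}, proving Schur positivity by surjections between cyclic modules, and understanding local Weyl modules. The Schur positivity conjecture for $\lie{sl}_d$ discussed in \cite{Fou15} has since been proved by Speyer \cite{Spe26}, and we do not treat the one-variable conjectures here. In two variables the same circle of problems leads to the ideals $J_\alpha$. They define quotients of the Weyl modules of \cite{FL04}, and Khoroshkin and Makedonskyi \cite{KM26a} have related the $n!/k$ conjecture to fusion products. Our proof assumes none of the conjectures on fusion products. It yields a presentation for a family of them (Corollary~\ref{cor-fusion}).

The partitions in the theorem are the coordinate points of a projective space inside the Hilbert scheme of $n$ points in the plane, and the $R/J_{\alpha^i}$ are fibers of the Procesi bundle $P$. The main point is that $P$ has a resolution
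\begin{equation}\label{eq-res}
\cdots\to F_2\to F_1\to F_0\to P\to0
\end{equation}
in which $F_0$ is trivial and every other $F_m$ is a summand of a sum of copies of $P(-1)$. Thus the cohomology of $P$ is controlled by higher cohomology of $P$ itself. On a projective space this forces $P$ to be $0$-regular. Self-duality and Beilinson's theorem then determine the restricted bundle.

The resolution comes from a description of $R\Gamma(P\otimes P)$, which to our knowledge is due to Boixeda Alvarez and Losev \cite{BL24}. As everything rests on it, we include a proof. It uses affine Springer fibers and Hessenberg varieties in the manner of Goresky, Kottwitz and MacPherson \cite{GKM04,GKM06} and Kivinen \cite{Kiv20}, and open subsets of the kind considered by Carlsson and Mellit \cite{CM21}.

Section~\ref{prelim} collects the results we quote. In Section~\ref{graded} we study a graded ring by means of a Hessenberg filtration, and in Section~\ref{resol} we use it to construct \eqref{eq-res}. Section~\ref{linear} describes the restriction of $P$ to projective spaces, and Section~\ref{pieri} proves the theorem. Section~\ref{fusion} returns to Weyl modules and fusion products.

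\section{Preliminaries}\label{prelim}

\subsection{}
We identify a partition $\alpha$ of $n$ with the set of cells $(i,j)$ with $j\ge0$ and $0\le i<\alpha_{j+1}$. Let $\Delta_\alpha=\det(x_r^iy_r^j)$, with rows $1\le r\le n$ and columns $(i,j)\in\alpha$. Put
\[
M_\alpha=\{f(\partial)\Delta_\alpha\mid f\in R\},\qquad J_\alpha=\{f\in R\mid f(\partial)\Delta_\alpha=0\}.
\]
Then $M_\alpha=J_\alpha^\perp$ for the pairing $\langle f,g\rangle=(f(\partial)g)(0)$. The variables $q$ and $t$ record the degrees in $x$ and $y$. The classical specialization $\Ht_\alpha|_{t=1}=\prod_j\Ht_{(\alpha_j)}$ (see \cite[VI.8]{Mac95}) and Haiman's theorem show that the Hilbert series of $M_\alpha$ at $t=1$ is
\begin{equation}\label{eq-hilb}
n!\prod_j\frac{[\alpha_j]_q!}{\alpha_j!}.
\end{equation}

\subsection{}
Let $H$ be the Hilbert scheme of ideals of colength $n$ in $\C[u,v]$. It is smooth and irreducible, and projective over $\C^{2n}/S_n$. The fiber over a cycle with $m$ distinct points is irreducible of dimension $n-m$ \cite{Bri77}. Let $B$ be the tautological bundle, with fibers $\C[u,v]/I$, and let $\cO(1)=\bigwedge^nB$. The ideal $I_\alpha\in H$ is spanned by the $u^iv^j$ with $(i,j)\notin\alpha$.

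Let $X\subset H\times\C^{2n}$ be the reduced fiber product over $\C^{2n}/S_n$. The direct image of $\cO_X$ on $H$ is denoted by $P$. It is a quotient of $R\otimes\cO$, and we write its fiber at $I$ as $R/J_I$.

\begin{thm}[Haiman \cite{Hai01,Hai02}]\label{haiman}\leavevmode
\begin{enumerate}
\item $P$ is locally free of rank $n!$, and $P^*\cong P(-1)$. Moreover $J_{I_\alpha}=J_\alpha$.
\item $X$ is flat over $\C[y]=\C[y_1,\dots,y_n]$.
\item $R\Gamma(H,P)=R$, concentrated in degree zero.
\item $\Phi=R\Gamma(H,P\otimes-)$ is an equivalence from the bounded derived category of coherent sheaves on $H$ to that of finitely generated $R\rtimes S_n$-modules.
\end{enumerate}
\end{thm}

Part (4) relies on \cite{BKR01}. Since $R\mathrm{Hom}(P^*,-)=R\mathrm{Hom}(R\rtimes S_n,\Phi(-))$, it gives $\Phi(P^*)\cong R\rtimes S_n$. As $\cO$ is a summand of $P$, it follows that
\begin{equation}\label{eq-minus}
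H^j(H,P(-1))=0\quad\text{for }j>0.
\end{equation}

We need two local facts from \cite{Hai01}. First, analytically near a cycle with multiplicities $n_1,\dots,n_m$, the scheme $H$ is the product of the Hilbert schemes of $n_1,\dots,n_m$ points. There $P$ is a sum of copies of the external product of their Procesi bundles. Second, let $U\subset H$ be the open set where $1,u,\dots,u^{n-1}$ is a basis of $B$. Its points are the ideals $(f(u),\,v-\sum_{j<n}c_ju^j)$ with $f$ monic of degree $n$. Over $U$, the equations of $X$ are
\begin{equation}\label{eq-chart}
f(u)=\prod_i(u-x_i),\qquad y_i=\sum_jc_jx_i^j\quad(1\le i\le n).
\end{equation}

\subsection{}\label{chow}
Let $\TT\subset GL_n$ be the diagonal torus, acting on $e_i\in\C^n$ with weight $y_i$. Chow groups and cohomology have complex coefficients. We use the following standard facts about a projective $\TT$-variety $Z$ with finitely many fixed points; see \cite{Bri97}.
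\begin{itemize}
\item The $\C[y]$-module $A_*^\TT(Z)$ is generated by $\TT$-stable subvarieties, and $A_*(Z)=A_*^\TT(Z)/(y)$.
\item For a subtorus $\TT'$, the map $A_*^\TT(Z^{\TT'})\to A_*^\TT(Z)$ becomes surjective after inverting the characters that are nontrivial on $\TT'$. Over $\C(y)$ the fixed points form a basis.
\item If $Z$ is smooth, it is paved by affine spaces and $A^*_\TT(Z)$ is free over $\C[y]$. Suppose also that $Z$ has finitely many $\TT$-stable curves. Then $A^*_\TT(Z)$ is the ring of functions $Z^\TT\to\C[y]$ whose values at the two ends of each such curve agree modulo the weight of the curve.
\end{itemize}

\section{A graded ring and its Hessenberg filtration}\label{graded}
Let $N$ be the ring of tuples $(f_w)_{w\in S_n}$ of elements of $R$ such that
\[
f_w-f_{(ij)w}\in(x_i-x_j,\,y_i-y_j)\qquad\text{for all }w\text{ and all }i\ne j.
\]
It contains $R$ as the constant tuples. It also contains $a_r=(x_{w(r)})_w$ and $b_r=(y_{w(r)})_w$ for $1\le r\le n$.

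\begin{thm}\label{thm-N}
The ring $N$ is generated by $R$ and the elements $a_r,b_r$. It is a free $\C[y]$-module.
\end{thm}

\subsection{}
Every tuple can be written uniquely as $f=\sum_\nu a^\nu f^\nu$, where $\nu\in\Z_{\ge0}^n$ and $f^\nu$ is a function $S_n\to\C[y]$. Comparing coefficients of monomials in $x$, we see that $f\in N$ if and only if
\begin{equation}\label{eq-string}
\sum_{\nu'\in\nu+\Z(\epsilon_r-\epsilon_{r'})}\big(f^{\nu'}(w)-f^{\nu'}(w\,(rr'))\big)\equiv0\pmod{y_{w(r)}-y_{w(r')}}
\end{equation}
for all $\nu$, $w$ and $r\ne r'$. Here the $\epsilon_r$ are the unit vectors. For a given $\nu$ put
\[
p_r=\nu_r+\frac{n-r}{n},\qquad e(\nu)=\sum_rp_r^2 .
\]
The $p_r$ are distinct modulo $\Z$. Order them as $p_{r_1}<\dots<p_{r_n}$ and set
\[
h(m)=\#\{r\mid p_r<p_{r_m}+1\},\qquad \ell=\#\{r\mid\nu_r=0\}=\#\{r\mid p_r<1\}.
\]
Since $p_{r_1}\ge0$, we have $\ell\le h(1)$. Fix a diagonal matrix $s$ with distinct eigenvalues and consider the Hessenberg variety
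\[
Y_\nu=\{V_1\subset\dots\subset V_n=\C^n\mid \dim V_m=m,\ sV_m\subset V_{h(m)}\}.
\]
It is smooth \cite{DPS92}. We label its fixed points by $w\in S_n$, with $V_m=\langle e_{w(r_1)},\dots,e_{w(r_m)}\rangle$. The tangent weights at $w$ are the $y_{w(r)}-y_{w(r')}$ with $0<p_r-p_{r'}<1$, and the corresponding curve joins $w$ to $w\,(rr')$. The function $b_{r_m}$ is the equivariant Chern class of $V_m/V_{m-1}$.

\begin{lem}\label{lem-lead}
Let $f\in N$, and let $e(\nu)$ be maximal among the $\nu$ with $f^\nu\neq0$. Then $f^\nu\in A^*_\TT(Y_\nu)$.
\end{lem}
\begin{proof}
If $|p_r-p_{r'}|<1$ and $c$ is a nonzero integer, then
\[
e(\nu+c(\epsilon_r-\epsilon_{r'}))-e(\nu)=2c(p_r-p_{r'})+2c^2>0 .
\]
So only $\nu'=\nu$ contributes to \eqref{eq-string}. What remains is the congruence required in \S\ref{chow}.
\end{proof}

\subsection{}
Let $Y_\nu^{(i)}\subset Y_\nu$ be the closed set where $V_\ell$ lies in the $i$-th coordinate hyperplane.

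\begin{lem}\label{lem-gen}
The $\C[y]$-module $A^*_\TT(Y_\nu)$ is generated by the polynomials in $b_1,\dots,b_n$ and the classes of $\TT$-stable subvarieties of the $Y_\nu^{(i)}$.
\end{lem}
\begin{proof}
Write $Y=Y_\nu$ and $Y^\circ=Y\setminus\bigcup_iY_\nu^{(i)}$. By the graded Nakayama lemma and excision, it is enough to show that the ring $A^*(Y^\circ)$ is generated by the classes $c_1(V_m/V_{m-1})$. We may assume that $Y^\circ\neq\emptyset$.

\emph{Step 1.} Let $E$ be the total space of the bundle $V_\ell$ over $Y^\circ$, and let $\eta_1,\dots,\eta_n$ be the coordinates of its tautological vector. Each locus $\{\eta_i=0\}$ is a subbundle of corank one. Its Chow group is therefore spanned by its restrictions to subvarieties $C\subset Y^\circ$. Such a restriction is the divisor of the function $\eta_i$ on $E|_C$, so it is zero in $A_*(E)$. Hence, for $E^\circ=\{\eta_1\cdots\eta_n\ne0\}$,
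\[
A^*(Y^\circ)\cong A^*(E)\cong A^*(E^\circ).
\]
Let $\mathbf 1=(1,\dots,1)$ and $Y_{\mathbf 1}=\{V_\bullet\in Y\mid\mathbf 1\in V_\ell\}\subset Y^\circ$. The torus action gives $E^\circ\cong\TT\times Y_{\mathbf 1}$. So $Y_{\mathbf 1}$ is smooth and projective, and the restriction $A^*(Y^\circ)\to A^*(Y_{\mathbf 1})$ is an isomorphism.

\emph{Step 2.} Repeat Step 1 after multiplying all spaces by $Y_{\mathbf 1}$. This shows that $A^*(Y\times Y_{\mathbf 1})$ maps onto $A^*(Y_{\mathbf 1}\times Y_{\mathbf 1})$. Since $Y$ is paved by affine spaces, the class of the diagonal of $Y_{\mathbf 1}$ has the form $\sum_j\sigma_j\times\tau_j$. As in \cite{ES93}, every $c\in A^*(Y_{\mathbf 1})$ then equals $\sum_j\deg(c\,\sigma_j)\tau_j$. So the cycle map is injective, and it suffices to show that the Chern classes generate $H^*(Y_{\mathbf 1})$.

\emph{Step 3.} Let $\cY$ be the scheme of pairs $(f,V_\bullet)$, where $f\in\C[\zeta]$ is monic of degree $n$ and $V_\bullet$ is a full flag in $\C[\zeta]/(f)$ with $\zeta V_m\subset V_{h(m)}$ and $1\in V_\ell$. It is projective over the affine space $\C^n$ of polynomials $f$. Its fiber over the characteristic polynomial of $s$ is $Y_{\mathbf 1}$. Let $\lie H$ be the space of matrices $\xi$ with $\xi\C^m\subset\C^{h(m)}$ for all $m$. Choosing a basis adapted to $V_\bullet$ presents $\cY$ as the free quotient of
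\[
\{(\xi,\eta)\in\lie H\times\C^\ell\mid \eta\text{ is a cyclic vector for }\xi\}
\]
by the upper triangular group. This set is open in a representation of that group. Hence $\cY$ is smooth, and $A^*(\cY)$ is generated by the classes $c_1(V_m/V_{m-1})$.

We claim that $\cY\to\C^n$ is smooth. If not, the differentials of $\tr\xi,\dots,\tr\xi^n$ on $\lie H$ are dependent at some $(\xi,\eta)$. Then some nonzero polynomial $g$ of degree less than $n$ satisfies $\tr(g(\xi)\xi')=0$ for all $\xi'\in\lie H$. Since $\ell\le h(1)$, the space $\lie H$ contains every matrix with image $\C\eta$. So $g(\xi)\eta=0$, which contradicts cyclicity. By Ehresmann's theorem we obtain $H^*(\cY)\cong H^*(Y_{\mathbf 1})$.

Finally, rescaling $\xi$ defines a $\C^*$-action on $\cY$ that contracts the base to $f=\zeta^n$. All limits at zero exist, and the fixed points are among the finitely many graded flags in $\C[\zeta]/(\zeta^n)$. The Bia{\l}ynicki-Birula cells therefore pave $\cY$, and $A^*(\cY)$ maps onto $H^*(\cY)$.
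\end{proof}

\subsection{}
We now lift these classes to $N$.

\begin{lem}\label{lem-lift}
Let $C\subset Y_\nu$ be a $\TT$-stable subvariety. There is an $f\in N$, homogeneous of degree $|\nu|$ in $x$, such that $f^\nu=[C]$ and all other $\nu'$ with $f^{\nu'}\ne0$ satisfy $e(\nu')<e(\nu)$. If $C\subset Y_\nu^{(i)}$, then $f\in x_iN$.
\end{lem}
\begin{proof}
Let $O=\C[[z]]$. Let $Z$ be the projective variety of chains of lattices
\[
O^n\supset\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_n=z\Lambda_0
\]
with $\dim O^n/\Lambda_0=|\nu|$, $\dim\Lambda_{m-1}/\Lambda_m=1$ and $zs\Lambda_m\subset\Lambda_m$ for all $m$. Its fixed points $\Lambda(\nu',w)$, for $|\nu'|=|\nu|$ and $w\in S_n$, are given by
\[
\Lambda_m=\bigoplus_{r\le m}z^{\nu'_r+1}Oe_{w(r)}\oplus\bigoplus_{r>m}z^{\nu'_r}Oe_{w(r)}.
\]

\emph{Step 1: orbits.} Let $\Omega$ be the $GL_n(O)$-orbit of chains through the points $\Lambda(\nu,w)$. The Jordan types of $z$ on the spaces $O^n/\Lambda_m$, for $0\le m<n$, determine $\nu$. The sum of the squares of all their parts is $n\,e(\nu)$ plus a constant. Jordan types decrease in the dominance order under specialization. So the fixed points in $\Omega$ are the $\Lambda(\nu,w)$, and those in $\overline\Omega\setminus\Omega$ have $e(\nu')<e(\nu)$.

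The Lie algebra $\lie i$ of endomorphisms preserving $\Lambda(\nu,w)$ is topologically spanned by the $z^cE_{w(r),w(r')}$ with $c\ge p_r-p_{r'}$. Reduction modulo $z$ thus gives an equivariant map $\pi$ from $\Omega$ to the flag variety, with $\pi(\Lambda(\nu,w))=w$. Under this map, $V_\ell$ is the image of $\Lambda_0$ in $\C^n$. The scheme $Z\cap\Omega$ is the zero locus of the section $g\mapsto g^{-1}(zs)g$ of the homogeneous bundle with fiber
\[
z\,\lie{gl}_n(O)\big/\big(z\,\lie{gl}_n(O)\cap\lie i\big).
\]
The coefficient of $z^1$ in this section shows that $\pi$ maps $Z\cap\Omega$ to $Y_\nu$.

The derivative of the section at $\Lambda(\nu,w)$ is $\operatorname{ad}(zs)$. It sends $z^cE_{ij}$ to a nonzero multiple of $z^{c+1}E_{ij}$ for $i\ne j$, so it is surjective. Its kernel has the basis
\[
z^{\lfloor p_r-p_{r'}\rfloor}E_{w(r),w(r')},\qquad p_r>p_{r'},
\]
and maps onto the tangent space of $Y_\nu$ at $w$. Hence, at the fixed points, $Z\cap\Omega$ is smooth over $Y_\nu$ and has dimension $\binom n2$. The same holds at every point. Indeed, the locus where it fails is closed and stable under $\TT$ and under rescaling $z$. Rescaling contracts $\Omega$ onto a copy of the flag variety, so this locus would contain a fixed point if it were nonempty. As this applies to every orbit, $\dim Z=\binom n2$.

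Put $\delta=\prod_{i<j}(y_i-y_j)$. The product of the tangent weights of $Z\cap\Omega$ at $\Lambda(\nu,w)$ is $\varepsilon\sgn(w)\delta$, where the sign $\varepsilon$ depends only on $\nu$.

\emph{Step 2: the element.} Let $\Gamma$ be the closure of $Z\cap\pi^{-1}(C)$. Write
\[
[\Gamma]=\sum_{\nu',w} m_{\nu',w}[\Lambda(\nu',w)]\quad\text{with }m_{\nu',w}\in\C(y),
\]
and put $f^{\nu'}(w)=\varepsilon\sgn(w)\,\delta\,m_{\nu',w}$. By Step 1, $f^\nu=[C]$, and the other nonzero $f^{\nu'}$ have $e(\nu')<e(\nu)$.

We check that $f\in N$, using \S\ref{chow}. A subtorus on which no root is trivial has the same fixed points in $Z$ as $\TT$. So the $m_{\nu',w}$ have poles only along the hyperplanes $y_i=y_j$. Let $\TT'$ be the kernel of the root $y_i-y_j$. A chain fixed by $\TT'$ is the direct sum of a chain in $Oe_i\oplus Oe_j$ and of chains in the other coordinate lines. The latter are discrete data. So $\dim Z^{\TT'}\le1$, by Step 1 for $n=2$.

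The class of a $\TT$-stable curve in $Z^{\TT'}$ is a constant multiple of
\[
\frac{[\Lambda(\nu',w)]-[\Lambda(\nu'',w')]}{y_i-y_j}.
\]
Here $w'\in\{w,(ij)w\}$, and $\nu'$ and $\nu''$ agree outside $w^{-1}\{i,j\}$. Therefore the poles along $y_i=y_j$ are simple, and they cancel in the sum of the $m_{\nu',w}$ over the index pairs occurring in \eqref{eq-string}. After multiplication by $\delta$, this says that the $f^{\nu'}(w)$ are polynomials and satisfy \eqref{eq-string}.

Finally, suppose that $C\subset Y_\nu^{(i)}$. Then on all of $\Gamma$, the $i$-th coordinate of every vector in $\Lambda_0$ is divisible by $z$. So $m_{\nu',w}\ne0$ implies $\nu'_{w^{-1}(i)}\ge1$, and every component of $f$ is divisible by $x_i$. The ideals in the definition of $N$ are prime and do not contain $x_i$. Hence $f/x_i\in N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-N}]
Fix a degree in $x$, and choose a total order on the $\nu$ of that degree which refines the order by $e(\nu)$. This filters the corresponding component of $N$. By Lemmas~\ref{lem-lead} and~\ref{lem-lift}, the subquotients are the free modules $A_\TT^*(Y_\nu)$. So $N$ is free over $\C[y]$. By Lemmas~\ref{lem-gen} and~\ref{lem-lift}, each subquotient is generated by the images of elements of $a^\nu\C[b]$ and of $\sum_ix_iN$. Induction on the degree in $x$ proves the first assertion.
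\end{proof}

\section{A resolution of the Procesi bundle}\label{resol}
We let $R$ act on $P\otimes P$ through the first factor.

\begin{thm}[cf.\ \cite{BL24}]\label{thm-PP}
The map $R\otimes R\to H^0(H,P\otimes P)$ is surjective, and $H^j(H,P\otimes P)=0$ for $j>0$.
\end{thm}
\begin{proof}
Sections of $P\otimes P$ are functions on $X\times_HX$. For $w\in S_n$, let $\iota_w\colon X\to X\times_HX$ be the graph of the map that puts the point $(x_{w(r)},y_{w(r)})$ in position $r$. Pulling back gives a ring homomorphism $H^0(P\otimes P)\to\prod_wR$. It is injective, because $P\otimes P$ is locally free and the $\iota_w$ cover $X\times_HX$ over the locus of reduced subschemes. The maps $\iota_w$ and $\iota_{(ij)w}$ agree where $(x_i,y_i)=(x_j,y_j)$, so the image lies in $N$. The image of $R\otimes R$ contains $R$ and all $a_r,b_r$. By Theorem~\ref{thm-N}, the first assertion holds and $H^0(P\otimes P)=N$.

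We prove the vanishing by induction on $n$. The case $n=1$ is trivial, so let $n\ge2$.

\emph{High degrees.} Let $\cK$ be the kernel of $R\otimes\cO\to P$. By Theorem~\ref{haiman}(3),
\[
H^j(P\otimes P)\cong H^{j+1}(P\otimes\cK)\quad\text{for }j\ge1.
\]
Let $\cK'\subset\cK$ be the sum of the images of all maps $\cO(-1)\to\cK$. Multiply the equations \eqref{eq-chart} by the section $1\wedge u\wedge\dots\wedge u^{n-1}$ of $\cO(1)$. By Cramer's rule, they then extend to global sections of $\cK(1)$. So $\cK/\cK'$ is supported on $H\setminus U$.

The fibers of $H$ over the affine variety $\C^{2n}/S_n$ have dimension at most $n-1$. Those of $H\setminus U$ have dimension at most $n-2$, since each fiber of dimension $n-1$ is irreducible and meets $U$. Thus cohomology vanishes above degree $n-1$, the functor $H^{n-1}$ is right exact, and $H^{n-1}(P\otimes\cK/\cK')=0$. By \eqref{eq-minus}, also $H^{n-1}(P\otimes\cK')=0$. We conclude that
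\begin{equation}\label{eq-high}
H^j(P\otimes P)=0\quad\text{for }j\ge\max(1,n-2).
\end{equation}

\emph{Low degrees.} Suppose that $j\ge1$ is minimal with $H^j(P\otimes P)\ne0$. By the local product structure and the induction hypothesis, this $R$-module is supported where all $n$ points coincide. So the $n-1$ elements $y_i-y_n$, for $i<n$, have a nonzero common kernel on it.

Let $\mathrm{Kos}$ denote the tensor product with the Koszul complex of these elements, placed in degrees $-(n-1),\dots,0$. Put $D=R\Gamma(P\otimes P)$. By Theorem~\ref{haiman}(2), $\mathrm{Kos}(D)$ computes the cohomology of a sheaf, so it has no cohomology in negative degrees. By Theorem~\ref{thm-N}, the cohomology of $\mathrm{Kos}(N)$ is concentrated in degree zero. Hence $\mathrm{Kos}(\tau_{\ge1}D)$ has no cohomology below degree $-1$. But its cohomology in degree $j-(n-1)$ is the common kernel found above. So $j\ge n-2$, which contradicts \eqref{eq-high}.
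\end{proof}

\begin{coro}\label{cor-res}
There is a finite exact sequence \eqref{eq-res} with the following properties. We have $F_0=R'\otimes\cO$ for a finite-dimensional subspace $R'\subset R$, and $F_0\to P$ is the natural map. For $m\ge1$, the bundle $F_m$ is a direct summand of a finite sum of copies of $P(-1)$.
\end{coro}
\begin{proof}
By Theorem~\ref{thm-PP}, $\Phi(P)$ is a module, and we can choose $R'$ so that $\Phi(R'\otimes\cO)=R\otimes R'$ maps onto it. The kernel has a finite resolution by finitely generated projective $R\rtimes S_n$-modules. Under $\Phi$, these correspond to summands of sums of copies of $P^*\cong P(-1)$. By Theorem~\ref{haiman}(4), the maps lift to a complex of sheaves. Its image under $\Phi$ is exact, so it is exact.
\end{proof}

\section{Linear families of ideals}\label{linear}
Let $V$ be a vector space of dimension $k$ and $\PP=\PP(V)$ the space of its lines. Let $\cQ=(V\otimes\cO_\PP)/\cO_\PP(-1)$. We call a morphism $\iota\colon\PP\to H$ a \emph{linear family} if $\iota^*\cO(1)\cong\cO_\PP(1)$. Fix one, and write $P_\PP=\iota^*P$.

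\subsection{}
The first step is a regularity statement.

\begin{lem}\label{lem-reg}
We have $H^i(\PP,P_\PP(-j))=0$ whenever $i\ge1$ and $i\ge j$. Moreover, the map $R\to H^0(\PP,P_\PP)$ is surjective.
\end{lem}
\begin{proof}
The sequence \eqref{eq-res} consists of vector bundles, so it stays exact on $\PP$. We use descending induction on $i$. There is nothing to prove for $i\ge k$. For $i<k$, it suffices to show that $H^{i+m}(\iota^*F_m(-j))=0$ for all $m\ge0$. For $m=0$ this holds because $i\ge1$ and $j\le k-1$. For $m\ge1$, the group is a summand of a sum of copies of $H^{i+m}(P_\PP(-j-1))$. This vanishes by induction, since $i+m\ge j+1$.

In particular, $H^m(\iota^*F_m)=0$ for all $m\ge1$. So the kernel of $\iota^*F_0\to P_\PP$ has no $H^1$, and $R'$ maps onto $H^0(P_\PP)$.
\end{proof}

\subsection{}
Together with self-duality, this determines the bundle.

\begin{thm}\label{thm-split}
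There are $S_n$-modules $W_0,\dots,W_{k-1}$ and an $S_n$-equivariant isomorphism
\[
P_\PP\cong\bigoplus_{p=0}^{k-1}W_p\otimes{\textstyle\bigwedge^p}\cQ .
\]
If $V$ is bigraded and $\iota$ is $(\C^*)^2$-equivariant, the $W_p$ are bigraded and the isomorphism can be chosen equivariant for this torus as well.
\end{thm}
\begin{proof}
Let $1\le j\le k$. By Serre duality and $P^*\cong P(-1)$,
\[
H^i(P_\PP(-j))^*\cong H^{k-1-i}\big(P_\PP(-(k+1-j))\big).
\]
If $i\le j-2$, the right hand side vanishes by Lemma~\ref{lem-reg}. If $i\ge j$, the left hand side does. So $P_\PP(-j)$ has cohomology only in degree $j-1$.

Beilinson's spectral sequence \cite{Bei78} for the sheaf $P_\PP(-1)$ has first page
\[
E_1^{-j,i}=H^i(P_\PP(-1-j))\otimes{\textstyle\bigwedge^j}\cQ^*,\qquad0\le j\le k-1 .
\]
It is concentrated in total degree zero. So $P_\PP(-1)$ has an equivariant filtration with these terms as subquotients. The bundles $\bigwedge^j\cQ^*$ have no higher extensions between them \cite{Bei78}, so the filtration splits. The splitting can be chosen equivariant, since the group is reductive. Finally, $\bigwedge^j\cQ^*\otimes\cO_\PP(1)\cong\bigwedge^{k-1-j}\cQ$ up to a character.
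\end{proof}

\section{The Pieri families}\label{pieri}
We now prove the theorem from the introduction.

\subsection{}
In case (A), let $V\subset\C[u,v]/I_\mu$ be spanned by the monomials $e_i$ of the cells $\mu\setminus\alpha^i$. This space is killed by $u$ and $v$, so each line $L\subset V$ gives an ideal $I_\mu+L\in H$. The pullback of $B$ is the quotient of a trivial bundle by $\cO_\PP(-1)$.

In case (B), let $V\subset(I_\gamma/(u,v)I_\gamma)^*$ be spanned by the coordinate functionals $e_i$ of the cells $\alpha^i\setminus\gamma$. Each line $L\subset V$ gives the ideal $\ker(I_\gamma\to L^*)\in H$. The pullback of $B$ is an extension of a trivial bundle by $\cO_\PP(1)$.

In both cases we obtain an equivariant linear family with $\iota(\C e_i)=I_{\alpha^i}$. The vector $e_i$ has weight $c/T_i$, where $c=T_\mu$ or $c=T_\gamma$ respectively.

\subsection{}
\emph{Proof of (1).} Let $J$ be the kernel of $R\to H^0(P_\PP)$. We have $H^0(\bigwedge^p\cQ)=\bigwedge^pV$ for $p<k$. Lemma~\ref{lem-reg} and Theorem~\ref{thm-split} therefore give
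\begin{equation}\label{eq-dec}
R/J\cong\bigoplus_{S\subsetneq\{1,\dots,k\}}W_{|S|}\otimes e_S,\qquad e_S=\bigwedge_{j\in S}e_j .
\end{equation}
The subspace $J_{\alpha^i}/J$ is the kernel of evaluation at the point $\C e_i$. On $\bigwedge^pV$, this evaluation is the projection to $\bigwedge^p(V/\C e_i)$. So $J_{\alpha^i}/J$ is the sum of the summands with $i\in S$.

The space $J^\perp\subset R$ is dual to $R/J$. Let $M^K\subset J^\perp$ be the summand dual to the one indexed by the complement $S$ of $K$. Then $M_i=J_{\alpha^i}^\perp=\bigoplus_{K\ni i}M^K$, as required. \qed

\subsection{}
\emph{Proof of (2).} Put $\phi_p=c^p\Frob W_p$. By \eqref{eq-dec},
\[
\Frob M^K=\phi_{k-|K|}\prod_{j\notin K}T_j^{-1}.
\]
Let $A_{ip}$ be the $p$-th elementary symmetric polynomial in the $T_j^{-1}$ with $j\ne i$. Summing over $K\ni i$ gives $\Ht_{\alpha^i}=\sum_{p=0}^{k-1}A_{ip}\phi_p$. The $T_i$ are distinct, and
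\[
\sum_{p=0}^{k-1}A_{ip}(-T_m)^p=\prod_{j\ne i}\Big(1-\frac{T_m}{T_j}\Big)
\]
vanishes exactly when $m\ne i$. This inverts the square matrix $(A_{ip})$ and yields
\[
\phi_p=\sum_{i=1}^k(-T_i)^p\Big(\prod_{j\ne i}\frac{T_j}{T_j-T_i}\Big)\Ht_{\alpha^i},
\]
which is the claimed formula. \qed

\subsection{}
\emph{Proof of (3).} The intersection is $M^{\{1,\dots,k\}}$. We take its Hilbert series from (2), set $t=1$ using \eqref{eq-hilb}, and let $q\to1$.

In case (A), let $\ell_i$ be the length of the row of $\mu$ that is shortened to give $\alpha^i$. The $\ell_i$ are distinct. Put $z_i=q^{\ell_i}$. At $t=1$, the monomial $T_i$ is proportional to $z_i^{-1}$, and the Hilbert series of $M_i$ is
\[
C(q)\,\frac{\log z_i}{z_i-1},\qquad C(q)=n!\,\frac{q-1}{\log q}\prod_j\frac{[\mu_j]_q!}{\mu_j!}.
\]
So the Hilbert series of the intersection is
\[
C(q)\sum_i\frac{g(z_i)}{\prod_{j\ne i}(z_i-z_j)},\qquad g(z)=\frac{z^{k-1}\log z}{z-1}.
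\]
As $q\to1$, we have $C(q)\to n!$. The sum is a divided difference, and it tends to the coefficient of $(z-1)^{k-1}$ in $g$. The $k$-th derivative of $z^{k-1}\log z$ is $(k-1)!/z$, so this coefficient is $1/k$.

In case (B), let $\ell_i$ be the length of the row of $\alpha^i$ that contains the added cell, and again put $z_i=q^{\ell_i}$. The $\ell_i$ are distinct, and now $T_i$ is proportional to $z_i$. The Hilbert series of $M_i$ is $C'(q)g(z_i)$, where $C'(q)\to n!$ and
\[
g(z)=\frac{z-1}{\log z}=\int_0^1z^s\,ds .
\]
The sum $\sum_ig(z_i)\prod_{j\ne i}z_j/(z_j-z_i)$ is the value at $0$ of the Lagrange interpolation polynomial of $g$. That polynomial tends to the Taylor polynomial of $g$ at $1$. So the sum tends to
\[
\int_0^1\sum_{m=0}^{k-1}(-1)^m\binom sm\,ds=\int_0^1\binom{k-1-s}{k-1}\,ds .
\]
This completes the proof of the theorem. \qed

\begin{rem}
For $\gamma=(2,1)$ and $k=3$, part (3) gives $24\cdot\frac5{12}=10$. Indeed, $M_{(3,1)}\cap M_{(2,2)}\cap M_{(2,1,1)}$ is spanned by the derivatives of the $3\times3$ minors of the matrix with rows $(1,x_r,y_r)$, $1\le r\le 4$. Its Frobenius series is $s_4+(q+t)s_{31}+qt\,s_{211}$.
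\end{rem}

\section{Weyl modules and fusion products}\label{fusion}

\subsection{}
Let $d\ge2$. For an $S_n$-stable ideal $J\subset R$, put
\[
G(J)=\big((\C^d)^{\otimes n}\otimes R/J\big)^{S_n}.
\]
The module $G(0)=S^n(\C^d\otimes\C[u,v])$ is the global Weyl module of highest weight $n\omega_1$ for $\lie{sl}_d\otimes\C[u,v]$. It is generated by its highest weight vector of degree zero \cite{FL04}. Taking $S_n$-invariants is exact, so $G(J+J')$ is the largest quotient of $G(0)$ that factors through both $G(J)$ and $G(J')$. For bigraded $J$, the character of $G(J)$ is $\Frob(R/J)$ in $d$ variables. The main theorem thus has the following form.

\begin{coro}
In cases (A) and (B), the kernels of the maps $G(0)\to G(J_{\alpha^i})$ generate a distributive lattice. The largest common quotient of the modules $G(J_{\alpha^i})$ has the bigraded character
\[
\sum_{i=1}^k\Big(\prod_{j\ne i}\frac{T_j}{T_j-T_i}\Big)\Ht_{\alpha^i}.
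\]
\end{coro}

\subsection{}
Let $n\ge2$ and let $c_1,\dots,c_{n-1}\in\C^2$ be distinct. The fusion product
\[
V(2\omega_1)_{c_1}\ast V(\omega_1)_{c_2}\ast\dots\ast V(\omega_1)_{c_{n-1}}
\]
is the associated graded module of the tensor product of these evaluation modules. The filtration is generated from the highest weight vector by the total degree in $u$ and $v$. Let $\lie a\subset\C[u,v]$ be the ideal of the $n-1$ points, let $\lie m$ be the ideal of $c_1$, and put $\lie b=\lie a\cap\lie m^2$. We write $\gr$ for the ideal of top degree forms. Since $\lie m\lie a\subset\lie b$, the two-dimensional space $\gr\lie a/\gr\lie b$ is killed by $u$ and $v$.

\begin{coro}\label{cor-fusion}
Let $I\ne I'$ be any two ideals strictly between $\gr\lie b$ and $\gr\lie a$. Then
\[
V(2\omega_1)_{c_1}\ast V(\omega_1)_{c_2}\ast\dots\ast V(\omega_1)_{c_{n-1}}\cong G(J_I+J_{I'}).
\]
In particular, this fusion product depends on the points only through $\gr\lie a$ and $\gr\lie b$.
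\end{coro}
\begin{proof}
Let $J\subset R$ be the ideal of the $S_n$-orbit of $(c_1,c_1,c_2,\dots,c_{n-1})$. It has colength $n!/2$. The tensor product is $G(J)$, so the fusion product is $G(\gr J)$.

Rescale all points by $\epsilon$. This gives flat families $\lie a_\epsilon,\lie b_\epsilon,J_\epsilon$, whose fibers at $\epsilon=0$ are $\gr\lie a,\gr\lie b,\gr J$. Extend the line $I/\gr\lie b$ to a line subbundle $I_\epsilon/\lie b_\epsilon$ of $\lie a_\epsilon/\lie b_\epsilon$. For $\epsilon\ne0$, the rescaled orbit lies in the fiber of $X$ over $I_\epsilon$. Since $X$ is closed, we get $J_I\subset\gr J$. In the same way $J_{I'}\subset\gr J$.

The ideals strictly between $\gr\lie b$ and $\gr\lie a$ form a linear family with $k=2$. As in \eqref{eq-dec}, we have $R/(J_I+J_{I'})\cong W_0$. Here
\[
P_\PP\cong (W_0\otimes\cO_\PP)\oplus (W_1\otimes\cO_\PP(1)),
\]
and $P^*\cong P(-1)$ forces $\dim W_0=\dim W_1=n!/2$. Comparing colengths gives $J_I+J_{I'}=\gr J$.
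\end{proof}

\end{document}
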